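\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{{\bf Proof. }}{\hfill$\square$\par\bigskip}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\CH}{{\cal H}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gr}{\operatorname{Gr}}

\title{Rational hypergeometric functions:\\
the residue space and the toric $g$-polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $A=(a_1,\ldots,a_n)$ be a family of lattice points on an affine
hyperplane which misses the origin. Every integral linear relation
between these points gives a differential equation with constant
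coefficients
$$
\partial^u f=\partial^v f\qquad
\Big(\sum u_ia_i=\sum v_ia_i\Big)
$$
for a function of $n$ variables. The solutions which are homogeneous for
the weights $a_i$ are the $A$-hypergeometric functions of Gelfand,
Kapranov and Zelevinsky \cite{GKZ}. Which of them are rational?

When $A$ is a single point, there is no equation, and the rational
solutions are the powers of $x$. The non-negative powers are killed by
differentiation, and the negative ones are multiples of derivatives of
$1/x$. When $A$ is a square, the equation is
$\partial_1\partial_4f=\partial_2\partial_3f$, and the part of $1/x$ is
played by
$$\frac{1}{x_1x_4-x_2x_3}.$$
When $A$ consists of three equally spaced points, the equation is
$\partial_1\partial_3f=\partial_2^2f$. The corresponding solution
$(x_2^2-4x_1x_3)^{-1/2}$ is not rational, and every rational solution is
killed by some derivative.

We answer the question for an arbitrary family $A$. Let $R_A$ be the
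space spanned by the rational $A$-hypergeometric functions. It is a
module over the algebra $\C[A]$ of the semigroup generated by $A$, which
acts by differentiation. Identifying each function with its derivatives,
we obtain a vector space $S_A$, the residue space, which describes $R_A$
modulo torsion. Let $P$ be the convex hull of $A$. Our main result
(Theorem \ref{main}) is the formula
$$
\dim S_A=g_s(P).
$$
Here $g_i(P)$ is the $i$-th coefficient of the toric $g$-polynomial,
which depends only on the face lattice of $P$, and $s$ is the degree of
the Ehrhart $h^*$-polynomial of $P$ in the lattice generated by $A$. For
every integral parameter in the interior of the cone spanned by $A$, the
space of rational solutions is isomorphic to $S_A$.

The torsion of $R_A$ is described by the residue spaces of the faces of
$P$ (Theorem \ref{faces}). Every non-zero rational hypergeometric
function has a non-zero derivative which represents an element of one of
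these spaces. This classifies the rational hypergeometric functions up to
differentiation. For a parameter outside the interior of the cone, we
obtain a filtration and an upper bound for the dimension, but no closed
formula.

The model for these statements is the work of Brion and Vergne
\cite{BV}. They study the rational functions with poles on an arrangement
of hyperplanes $\Delta$, under the action of differential operators with
constant coefficients. Modulo torsion, this module is generated by a
finite dimensional space $S_\Delta$, the target of the Jeffrey-Kirwan
residue. Their space is a special case of ours. If $A$ is the Cayley
configuration of an essential system of Laurent polynomials, then $S_A$
is isomorphic to $S_\Delta$ for an explicit arrangement $\Delta$ (Theorem
\ref{cayley}). It is spanned by sums of Grothendieck residues, and the
only relations between them are the Orlik-Solomon relations. The same
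holds whenever $P$ is Gorenstein and $S_A\neq0$. We do not claim that such
residues span $S_A$ for every $A$.

The classification of rational $A$-hypergeometric functions was set as a
long-term goal by Cattani, Dickenstein and Sturmfels \cite{CDS1}. They
treated circuits, and determined the possible denominators when
$\dim P\leq 3$. The rational solutions were known for monomial curves
\cite{CDD}. The space $S_A$ was known for Lawrence configurations
\cite{CDS2}, and in codimension two by the work of Cattani, Dickenstein
and Rodriguez Villegas \cite{CD,CDR}. Theorem \ref{cayley} extends the
count of \cite{CDS2} from binomials to arbitrary Laurent polynomials. For
$r+1$ polynomials in $r$ variables, it shows that $S_A$ is the line
spanned by the toric residue. This is predicted by Conjecture 5.7 of
\cite{CDS1}, and was proved in \cite{CDR} in codimension two.

Our proof uses the mixed Hodge structure of a hypersurface in a torus.
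Its relation to hypergeometric equations is due to Batyrev \cite{Ba} and
Stienstra \cite{Sti}, and the periods we use are the Euler-Mellin
integrals of \cite{BFP}. The appearance of $g$-polynomials in its weight
filtration goes back to Denef and Loeser \cite{DL}; see also
\cite{BB,RW}. These works give composition factors, whereas a rational
solution is a subrepresentation of the monodromy. The new point is that
no derivative of such a solution vanishes, and that this forces its Hodge
type to be extremal (Proposition \ref{invariants}). For irreducible
systems, a related extremality appears in Beukers' criterion for
algebraicity \cite{Be}.


\section{Rational hypergeometric functions: the residue space}

Let $M$ be a lattice of rank $N+1$, and let $A=(a_1,\ldots,a_n)$ be a
family which generates $M$. We assume that some linear form
$\beta\mapsto|\beta|$ takes the value 1 on every $a_i$. For $u\in\N^n$,
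we write $Au=\sum u_ia_i$. The convex hull $P$ of $A$ has dimension $N$.
We denote its normalized volume by $\vol(P)$, the cone which it spans by
$C$, and the set of points of $M$ in the interior of $C$ by $C^0$. Set
$$
c:=\min_{\beta\in C^0}|\beta|,\qquad s:=N+1-c.
$$
These are the {\bf codegree} and the {\bf degree} of $P$. By Ehrhart
reciprocity, $s$ is the degree of the $h^*$-polynomial.

The {\bf toric $g$-polynomial} $g_P(q)=\sum g_i(P)q^i$ is defined
recursively \cite{St1} by $g_\emptyset=1$, by $\deg g_P\leq N/2$, and by
\begin{equation}\label{g}
q^{N+1}g_P(q^{-1})=\sum_Q\,(q-1)^{N-\dim Q}\,g_Q(q).
\end{equation}
The sum runs over all faces $Q$ of $P$, including $P$ and the empty face,
of dimension $-1$. For example, $g_0(P)=1$, and $g_1(P)$ is the number of
vertices minus $N+1$.

A function $f(x_1,\ldots,x_n)$ is {\bf hypergeometric with parameter}
$\beta\in M\otimes\C$ if
\begin{equation}\label{system}
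\partial^uf=\partial^vf\quad\hbox{when }Au=Av,\qquad
\sum_i\lambda(a_i)\,x_i\partial_if=-\lambda(\beta)f
\end{equation}
for all linear forms $\lambda$ on $M$. Our sign is opposite to the usual
one, so that $\partial_if$ has parameter $\beta+a_i$, and the interior of
$C$ is the Euler-Jacobi cone of \cite{CDR}.

Let $R_A(\beta)$ be the space of rational solutions. A rational function
which is homogeneous under a torus transforms by a character, so
$R_A(\beta)=0$ unless $\beta\in M$. The sum
$$R_A:=\bigoplus_{\beta\in M}R_A(\beta)$$
is a graded module over the domain $\C[A]$, the quotient of
$\C[\partial_1,\ldots,\partial_n]$ by the binomials in (\ref{system}). A
solution is {\bf stable} if none of its derivatives vanishes. The torsion
submodule of $R_A$ is spanned by the solutions which are not stable.

The {\bf residue space} $S_A$ is the direct limit of the spaces
$R_A(\beta)$ under the maps $\partial^u:R_A(\beta)\to R_A(\beta+Au)$. The
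kernel of the natural map
$$Res_A:R_A(\beta)\to S_A$$
consists of the solutions which are not stable. Finally, set
$G_A:=\bigoplus_{\beta\in C^0}R_A(\beta)$.

\begin{theorem}\label{main}
The space $S_A$ has dimension $g_s(P)$. For every $\beta\in C^0$, the map
$Res_A:R_A(\beta)\to S_A$ is an isomorphism. In particular, the
$\C[A]$-module $G_A$ is the direct sum of $g_s(P)$ copies of $\C[C^0]$.
\end{theorem}

\noindent
{\bf Remark.} The number of stable rational solutions thus depends only
on the lattice polytope $P$, and not on the choice of the generating
points in it. It is zero as soon as $kP$ has an interior lattice point
for some $k\leq (N+1)/2$, for then $s>N/2$. If $P$ is a simplex, then
$g_P=1$, so that there is a stable rational solution only if $P$ is
unimodular.
\bigskip

The proof occupies the rest of this section and the next two. For a face
$Q$ of $P$, let $\p_Q\subset\C[A]$ be the ideal generated by the
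$\partial_i$ such that $a_i\notin Q$. These are all the graded prime
ideals of $\C[A]$. If $f$ is a solution of (\ref{system}), the module
$\C[A]f$ is graded by the eigenvalues of the Euler operators. Hence its
associated primes are among the $\p_Q$, and each of them is the
annihilator of a derivative of $f$. We call the corresponding faces $Q$
the {\bf faces of} $f$.

\begin{lemma}\label{stable}
Let $\beta\in C^0$, and let $B$ be an open ball in $\C^n$.

1) Every non-zero solution on $B$ with parameter $\beta$ is stable.

2) The space of these solutions has dimension at most $\vol(P)$.
\end{lemma}
\begin{proof}
1) This is \cite[Corollary 4.5.13]{SST}; here is a short proof. Let $Q$
be a face of $f$, and let $\partial^uf$ have annihilator $\p_Q$. This
function involves only the variables $x_i$ with $a_i\in Q$. By the Euler
equations, its parameter $\beta+Au$ lies in the linear span of $Q$. As
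$\beta+Au$ is interior to $C$, we have $Q=P$. So $\C[A]f$ has no torsion.

2) Outside a proper algebraic subset of the space of parameters, the
system (\ref{system}) has holonomic rank $\vol(P)$; see \cite{MMW}. The
points $\beta+Au$ are Zariski dense, so one of them lies outside this
subset. By 1), the corresponding map $\partial^u$ is injective on
solutions.
\end{proof}


\section{Periods and the Hodge filtration}

Write $M=\Z\oplus M'$ and $\beta=(|\beta|,\beta')$. Let $T$ be the torus
of dimension $N$ with character group $M'$. For $x\in\C^n$, set
$$
\psi_x(t):=\sum_i x_it^{a_i'},\qquad Z_x:=\{t\in T,\ \psi_x(t)=0\}.
$$
Let $X$ be a smooth projective toric compactification of $T$ whose fan
refines the normal fan of $P$, and let $D=X\setminus T$. The $\psi_x$ form
a linear system without base points on $X$; we denote its members by
$\overline Z_x$. By Bertini's theorem, $\overline Z_x$ is smooth and
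transverse to all orbits for $x$ in a dense Zariski open subset $U$ of
$\C^n$. We shrink $U$ whenever this is convenient, which does not change
monodromy groups. The spaces
$$
\CH_x:=H^N(X\setminus\overline Z_x,\,D\setminus\overline Z_x;\,\Q)
$$
form a variation of mixed Hodge structure $\CH$ on $U$, with filtrations
$W$ and $F$. We use the following general facts, which hold for the
variations of geometric origin and their duals.

\smallskip
(a) The Gauss-Manin connection has regular singularities \cite{D1}. In
particular, a single-valued flat section is algebraic.

(b) The invariants of the monodromy carry a mixed Hodge structure for
which the inclusion into every fibre is a morphism (theorem of the fixed
part, \cite{SZ,Sa}).

(c) The local systems $\Gr^W_k$ are semisimple \cite[4.2.6]{D2}.
\smallskip

We also use the Gysin sequence
\begin{equation}\label{gysin}
\cdots\to H^j_c(T)\to
H^j(X\setminus\overline Z_x,D\setminus\overline Z_x)\to
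H^{j-1}_c(Z_x)(-1)\to H^{j+1}_c(T)\to\cdots
\end{equation}
For $\beta\in C^0$ and $k=|\beta|$, consider the form
$$
\omega_\beta:=(-1)^{k-1}(k-1)!\;\frac{t^{\beta'}}{\psi_x(t)^k}\,\frac{dt}{t},
$$
where $dt/t$ is an invariant volume form on $T$. It is regular along $D$,
and it defines a class in $\CH_x\otimes\C$.

\begin{lemma}\label{hodge}
1) For $p\geq0$, the space $F^p\CH_x$ is spanned by the $\omega_\beta$
such that $\beta\in C^0$ and $|\beta|=N+1-p$. In particular,
$F^{s+1}\CH_x=0$.

2) The pair $(X\setminus\overline Z_x,D\setminus\overline Z_x)$ has
cohomology in degree $N$ only, and $\dim\CH_x=\vol(P)$.
\end{lemma}
\begin{proof}
Since $\overline Z_x$ is smooth and transverse to $D$, the cohomology of
the pair is computed by the complex
$\Omega_X^\bullet(\log D)(-D)(*\overline Z_x)$, and the Hodge filtration
is induced by the order of the pole (the local computation of
\cite[3.1.11]{D2}). That is, $F^p$ is the image of the hypercohomology of
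the subcomplex with terms
$$
\Omega^j_X(\log D)\big(-D+(j-p+1)\overline Z_x\big),\qquad p\leq j\leq N.
$$
The bundles $\Omega^j_X(\log D)$ are trivial, and $-D$ is the canonical
divisor $K_X$. For $k\geq1$, the sheaf ${\cal O}(K_X+k\overline Z_x)$ has
no higher cohomology, and its sections have a basis indexed by the
interior lattice points of $kP$ (\cite[Theorem 9.2.7]{CLS} and Serre
duality). So the hypercohomology is computed by global sections. It
vanishes in degrees greater than $N$, and in degree $N$ it is spanned by
the $\omega_\beta$ with $|\beta|=N+1-p$. This proves 1).

The vanishing in degrees less than $N$ follows from (\ref{gysin}), because
$T$ and $Z_x$ are smooth and affine. For $N\geq1$, the Euler
characteristic of $T$ is 0 and that of $Z_x$ is $(-1)^{N-1}\vol(P)$
\cite{DK}, which gives the dimension. The case $N=0$ is clear.
\end{proof}

Fix a ball $B\subset U$. Let $E$ be the complex vector space of flat
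sections on $B$ of the dual local system $\CH^*$, and let
$E^{inv}\subset E$ be the space of invariants of the monodromy. For
$v\in E$ and $\beta\in C^0$, set
$$f_{v,\beta}(x):=\langle v,\omega_\beta\rangle.$$

\begin{proposition}\label{periods}
For every $\beta\in C^0$, the map $v\mapsto f_{v,\beta}$ is an isomorphism
from $E$ onto the space of solutions on $B$ with parameter $\beta$. We have
$\partial_if_{v,\beta}=f_{v,\beta+a_i}$, and $f_{v,\beta}$ is rational if
and only if $v\in E^{inv}$.
\end{proposition}
\begin{proof}
We have $\partial_i\omega_\beta=\omega_{\beta+a_i}$. This gives the
formula for derivatives, and the first equations of (\ref{system}). The
Euler equation for $\lambda=|\cdot|$ expresses the homogeneity of
$\omega_\beta$ in $x$. A linear form $\lambda$ on $M'$ is an invariant
vector field on $T$, and
$$
\Big(\lambda(\beta')+\sum_i\lambda(a'_i)\,x_i\partial_i\Big)\omega_\beta
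=d(\iota_\lambda\omega_\beta)
$$
is a coboundary in the complex of Lemma \ref{hodge}. So $f_{v,\beta}$ is a
solution.

Assume that $f_{v,\beta}=0$, and let $\gamma\in C^0$. As $A$ generates
$M$, we can write $\gamma+Au'=\beta+Au$ with $u,u'\in\N^n$. Then
$\partial^{u'}f_{v,\gamma}=\partial^uf_{v,\beta}=0$, whence
$f_{v,\gamma}=0$ by Lemma \ref{stable}. Since the $\omega_\gamma$ span
$\CH_x\otimes\C$, we get $v=0$. Our map is thus injective, and it is
bijective by the dimension statements of Lemmas \ref{stable} and
\ref{hodge}.

If $v$ is invariant, then $f_{v,\beta}$ is rational by (a). If
$f_{v,\beta}$ is rational, it is fixed by the monodromy, and so is $v$ by
injectivity.
\end{proof}

The next statement is the key step.

\begin{proposition}\label{invariants}
The weights of $\CH$ are at most $2s$, and $E^{inv}$ is the space of
invariants of $W_{-2s}\CH^*=(\Gr^W_{2s}\CH)^*$.
\end{proposition}
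\begin{proof}
Since $F^{s+1}\CH=0$, Hodge symmetry shows that all Hodge types $(p,p')$
of $\CH$ satisfy $p\leq s$ and $p'\leq s$. So the weights are at most
$2s$, and $F^{-s}\CH^*=\CH^*$.

Let $v\in F^{1-s}E^{inv}$. By (b), $v$ lies in $F^{1-s}\CH^*_x$ for {\it
every} $x\in U$, which means that it is orthogonal to $F^s\CH_x$. Choose
$\beta\in C^0$ with $|\beta|=c$. Then $\omega_\beta\in F^s\CH_x$, so that
$f_{v,\beta}$ vanishes identically. By Proposition \ref{periods}, $v=0$.

Thus the mixed Hodge structure $E^{inv}$ satisfies
$F^{-s}E^{inv}=E^{inv}$ and $F^{1-s}E^{inv}=0$. By Hodge symmetry, it is
pure of type $(-s,-s)$. Hence it lies in $W_{-2s}\CH^*$.
\end{proof}

\noindent
{\bf Remark.} The same argument applies on any finite \'etale cover of
$U$, and shows that an algebraic solution with parameter in $C^0$ comes
from $W_{-2s}\CH^*$. Conversely, this variation is polarizable of type
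$(-s,-s)$ and has an integral structure, so its monodromy is finite. It is
therefore the space of all algebraic solutions.


\section{The constant part of the cohomology}

It remains to count the invariants in the graded pieces of the weight
filtration.

\begin{proposition}\label{count}
The space of invariants of $\Gr^W_k\CH$ is zero if $k$ is odd, and has
dimension $g_i(P)$ if $k=2i$.
\end{proposition}

The proof is by induction over the faces of $P$. In this section, as in
Lemma \ref{hodge}, we do not need $A$ to generate $M$, and it does no harm
if some coordinates $x_i$ do not occur in $\psi_x$. So every statement
applies to the faces as well. For a non-empty face $Q$, we denote by $Z_Q$
and $\CH_Q$ the family of hypersurfaces and the variation on $U$ attached
to the points $a_i\in Q$, in the lattice obtained by intersecting $M$ with
the linear span of $Q$.

\begin{lemma}\label{top}
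The weights of $\CH$ are at most $N+1$, and $\Gr^W_{N+1}\CH$ has no
non-zero invariant.
\end{lemma}
\begin{proof}
We may assume that $N\geq1$. The space $H^N_c(T)$ has weight 0, and the
weights of $H^{N-1}_c(Z_x)$ are at most $N-1$. The first assertion follows
from (\ref{gysin}). The kernel of
$H^{N-1}_c(Z_x)\to H^{N-1}(\overline Z_x)$ is a quotient of
$H^{N-2}(\overline Z_x\cap D)$, so its weights are at most $N-2$. Hence
the residue along $\overline Z_x$ embeds $\Gr^W_{N+1}\CH_x$ into
$H^{N-1}(\overline Z_x)(-1)$. The image is killed by the Gysin map to
$H^{N+1}(X)$. In other words, it is orthogonal to the classes restricted
from $X$.

The set of pairs $(x,t)\in\C^n\times X$ with $t\in\overline Z_x$ is a
vector bundle over $X$. By the global invariant cycle theorem
\cite[4.1.1]{D2}, every invariant of $H^{N-1}(\overline Z_x)$ is the
restriction of a class on this bundle, hence of a class on $X$. By (c),
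the cup product is non-degenerate on the invariants. So an invariant which
is orthogonal to the classes restricted from $X$ is zero.
\end{proof}

Let ${\cal K}$ be the Grothendieck group of local systems on $U$. Let $z$
be a variable, and $q=z^2$. For a variation ${\cal V}$, and for a family
of varieties $Y$ over $U$, set
$$
[{\cal V}]:=\sum_k\,[\Gr^W_k{\cal V}]\,z^k,\qquad
[Y]:=\sum_j(-1)^j[H^j_c(Y_x)]
$$
in ${\cal K}[z,z^{-1}]$. The class $[Y]$ is additive, and the affine line
has class $q$. Let $*$ be the involution which takes duals and inverts
$z$. If $Y$ is smooth and projective of relative dimension $m$, then
$q^m[Y]^*=[Y]$. By (\ref{gysin}) and Lemma \ref{hodge}, we have
\begin{equation}\label{class}
(-1)^{\dim Q}[\CH_Q]=(q-1)^{\dim Q}-q\,[Z_Q].
\end{equation}

\begin{lemma}\label{recursion}
With the convention $[\CH_\emptyset]=1$, we have
$$
q^{N+1}[\CH]^*=\sum_Q\,(q-1)^{N-\dim Q}\,[\CH_Q].
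$$
\end{lemma}
\begin{proof}
For a cone $\tau$ of the fan of $X$, let $O_\tau$ be the corresponding
orbit. The family $\overline Z\cap\overline{O_\tau}$ is smooth and
projective of relative dimension $N-1-\dim\tau$, or empty. By inclusion
and exclusion,
$[Z]=\sum_\tau(-1)^{\dim\tau}[\overline Z\cap\overline{O_\tau}]$. Since
the fan is simplicial, it follows that
$$
q^{N-1}[Z]^*=\sum_\tau(-q)^{\dim\tau}[\overline Z\cap\overline{O_\tau}]
=\sum_\tau(1-q)^{\dim\tau}[\overline Z\cap O_\tau].
$$
The relative interior of $\tau$ lies in the relative interior of the
normal cone of a unique non-empty face $Q$. Then $\overline Z\cap O_\tau$
is the product of $Z_Q$ and a torus of dimension $N-\dim Q-\dim\tau$. The
sum of the $(-1)^{\dim\tau}$ over the cones attached to a given $Q$ is
$(-1)^{N-\dim Q}$. Therefore
$$
q^{N-1}[Z]^*=\sum_{Q\neq\emptyset}(1-q)^{N-\dim Q}\,[Z_Q].
$$
Using (\ref{class}), first for $P$ and then for its faces, we obtain
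\begin{align*}
q^{N+1}[\CH]^*
&=q(q-1)^N-\sum_{Q\neq\emptyset}(q-1)^{N-\dim Q}(-1)^{\dim Q}q\,[Z_Q]\\
&=q(q-1)^N-(q-1)^N\sum_{Q\neq\emptyset}(-1)^{\dim Q}
+\sum_{Q\neq\emptyset}(q-1)^{N-\dim Q}[\CH_Q].
\end{align*}
By Euler's relation, $\sum_{Q\neq\emptyset}(-1)^{\dim Q}=1$. So the first
two terms add up to $(q-1)^{N+1}$, the term of the empty face.
\end{proof}

\noindent
{\bf Proof of Proposition \ref{count}.} Let
$e:{\cal K}[z,z^{-1}]\to\Z[z,z^{-1}]$ be the map which takes the
multiplicity of the trivial local system. By (c), the coefficients of
$e[\CH]$ are the dimensions that we want. By induction, we have
$e[\CH_Q]=g_Q(z^2)$ for all faces $Q\neq P$. Set
$\delta(z):=e[\CH]-g_P(z^2)$. Comparing Lemma \ref{recursion} with
(\ref{g}), we get
$$z^{2N+2}\,\delta(z^{-1})=\delta(z).$$
By Lemma \ref{top}, all exponents in $\delta$ are at most $N$. Those on
the left-hand side are then at least $N+2$, so $\delta=0$.
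\hfill$\square$
\bigskip

\noindent
{\bf Proof of Theorem \ref{main}.} Proposition \ref{periods} identifies
all the spaces $R_A(\beta)$, $\beta\in C^0$, with $E^{inv}$, compatibly
with derivatives. Every point of $M$ can be moved into $C^0$ by adding
some $Au$. Hence $S_A=E^{inv}$, and $Res_A$ is bijective on each of these
spaces. By Propositions \ref{invariants} and \ref{count}, together with
(c), the dimension of $E^{inv}$ is $g_s(P)$.
\hfill$\square$


\section{Residue along a face}

We now describe the torsion of $R_A$. For a non-empty face $Q$, let $M_Q$
be the lattice generated by the $a_i\in Q$, and let $S_Q$ be the residue
space of this subfamily. By Theorem \ref{main}, its dimension is
$$\rho(Q):=g_{s(Q)}(Q),$$
where $s(Q)$ is the degree of $Q$ in the lattice $M_Q$. For the empty
face, we set $M_\emptyset=0$, $S_\emptyset=\C$ and $\rho(\emptyset)=1$.
Let $R^k_A(\beta)$ be the subspace of $R_A(\beta)$ consisting of the
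functions whose faces all have dimension at most $k$. These subspaces
increase from $R_A^{-2}(\beta)=0$ to $R_A^N(\beta)=R_A(\beta)$. We say
that $Q$ is {\bf adapted} to $\beta$ if $\beta+Au\in M_Q$ for some
$u\in\N^n$.

\begin{theorem}\label{faces}
For every $\beta\in M$ and every $k$, there is a natural injection
$$
R^k_A(\beta)/R^{k-1}_A(\beta)\longrightarrow\bigoplus_Q S_Q,
$$
where $Q$ runs over the faces of dimension $k$ adapted to $\beta$. In
particular,
$$\dim R_A(\beta)\leq\sum_{Q\ {\rm adapted\ to}\ \beta}\rho(Q).$$
A given summand $S_Q$ is contained in the image once $\beta$ is translated
by a point of $M_Q$ far enough inside the cone spanned by $Q$. The
associated primes of $R_A$ are exactly the $\p_Q$ such that
$\rho(Q)\neq0$.
\end{theorem}
\begin{proof}
Let $f\in R^k_A(\beta)$, and let $Q$ have dimension $k$. Denote by
$\partial_Q$ the product of the $\partial_i$ with $a_i\in Q$. After
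inverting $\partial_Q$, the only associated primes of $\C[A]f$ which
survive come from faces containing $Q$; so at most $\p_Q$ survives. Hence,
for large $j$, the function $h=\partial_Q^jf$ is killed by a power of
$\p_Q$. It is then a polynomial in the variables outside $Q$:
$$h=\sum_u h_u\,\frac{x^u}{u!},$$
where $u$ is supported outside $Q$, and $h_u$ is a rational function of
the variables in $Q$. Each $h_u$ is hypergeometric for the points of $Q$,
and it vanishes unless $\beta+Au\in M_Q$. If $u$ and $u'$ both satisfy
this condition, then $Au+Av=Au'+Av'$ for some $v,v'$ supported in $Q$, and
(\ref{system}) gives $\partial^vh_u=\partial^{v'}h_{u'}$. So all these
$h_u$ have the same class in $S_Q$, which we call $Res_Q(f)$. If $Q$ is not
adapted to $\beta$, then $h=0$.

The class $Res_Q(f)$ is zero exactly when a power of $\partial_Q$ kills
$f$, that is, when $Q$ is not a face of $f$. So the common kernel of the
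maps $Res_Q$ is $R^{k-1}_A(\beta)$.

Conversely, let $Q$ be adapted to $\beta$, and let $\xi\in S_Q$. There are
only finitely many $u$ supported outside $Q$ with $\beta+Au\in M_Q$,
because some linear form vanishes on $Q$ and is positive on the other
$a_i$. After translating $\beta$ as in the statement, all these points
$\beta+Au$ lie in the relative interior of the cone spanned by $Q$. For
such a point $\gamma$, Theorem \ref{main} gives a unique representative
$\xi_\gamma$ of $\xi$ with parameter $\gamma$. Set $\xi_\gamma=0$ for
$\gamma\notin M_Q$, and
$$f:=\sum_u\xi_{\beta+Au}\,\frac{x^u}{u!}.$$
For $v\in\N^n$, the coefficient of $x^u/u!$ in $\partial^vf$ is
$\xi_{\beta+Av+Au}$, which depends only on $Av$. The Euler equations hold
term by term. So $f\in R_A(\beta)$. This function is killed by a power of
$\p_Q$, and $Res_Q(f)=\xi$. The last assertion follows, since every face
is adapted to $\beta=0$.
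\end{proof}

In particular, every non-zero rational hypergeometric function has a
non-zero derivative of the form $\xi_\gamma$, for some face $Q$ with
$\rho(Q)\neq0$ and some $\xi\in S_Q$.


\section{Cayley configurations and Orlik-Solomon relations}

Let $A_1,\ldots,A_\ell$ be non-empty finite subsets of $\Z^r$. Their {\bf
Cayley configuration} is
$$
A=\bigcup_j\,\{e_j\}\times A_j\ \subset\ \Z^\ell\times\Z^r,
$$
and we assume that it generates this lattice. The coordinates $x$ are the
coefficients of Laurent polynomials $\psi_1,\ldots,\psi_\ell$ on
$T'=(\C^*)^r$, with supports $A_1,\ldots,A_\ell$. For
$K\subset\{1,\ldots,\ell\}$, let $Z_K\subset T'$ be the set of common zeros
of the $\psi_j$, $j\in K$.

Let $V_j\subset\C^r$ be the span of the differences of points of $A_j$,
and choose generic vectors $v_j\in V_j$. We say that $K$ is {\bf
independent} if the $v_j$, $j\in K$, are linearly independent, and that it
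is a {\bf basis} if moreover $|K|=r$. The pairs $(x,t)$ with $t\in Z_K$
form a vector bundle over $T'$. On this bundle, the logarithmic
differential of $\psi_j$ at $t$ is a generic element of $V_j$, for
$j\in K$. It follows that, for generic $x$, the set $Z_K$ is non-empty
exactly when $K$ is independent. It is then smooth of dimension $r-|K|$,
and the monodromy permutes its components transitively.

We call the configuration {\bf essential} if each $v_j$ is a linear
combination of the others. By genericity, the span of the $v_j$ then
contains every $V_j$, so it is $\C^r$. For $\ell=r+1$, this is the notion
of \cite{CDS1}.

Assume that $A$ is essential. Let $V$ be the dual of the space of linear
relations between $v_1,\ldots,v_\ell$, and let $\alpha_j\in V$ be the
$j$-th coefficient of a relation. The $\alpha_j$ are non-zero, they span
$V$, and we may take them distinct by rescaling the $v_j$. Set
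$\Delta=\{\alpha_1,\ldots,\alpha_\ell\}$. The bases of $\Delta$ are indexed
by the complements $K^c$ of the bases $K$. The space $S_\Delta$ of
\cite{BV} is spanned by the rational functions on $V^*$
$$
\phi_K:=\epsilon(K,K^c)\,
\frac{\det(\alpha_j)_{j\in K^c}}{\prod_{j\in K^c}\alpha_j},
$$
where $\epsilon$ is the sign of the permutation which sorts its argument.

On the other hand, let $K$ be a basis, and let $\beta=(k,\gamma)$ with all
$k_j\geq1$. Consider the sum of Grothendieck residues
$$
R_K(\beta):=\prod_{j=1}^\ell(-1)^{k_j-1}(k_j-1)!\;
\sum_{\zeta\in Z_K}Res_\zeta\,
\frac{t^\gamma}{\psi_1^{k_1}\cdots\psi_\ell^{k_\ell}}\,\frac{dt}{t},
$$
taken with respect to the $\psi_j$, $j\in K$, in increasing order. It is a
rational function of $x$, being symmetric in the points $\zeta$. As in
Proposition \ref{periods}, it is hypergeometric with parameter $\beta$,
and $\partial_iR_K(\beta)=R_K(\beta+a_i)$. So it defines an element $R_K$
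of $S_A$.

\begin{theorem}\label{cayley}
If $A$ is an essential Cayley configuration, then $s=r$, and there is an
isomorphism
$$S_\Delta\longrightarrow S_A,\qquad \phi_K\longmapsto R_K.$$
Thus every stable rational $A$-hypergeometric function has a derivative
which is a linear combination of the residues $R_K(\beta)$.
\end{theorem}

We first compute the relevant coefficient of the $g$-polynomial.

\begin{lemma}\label{euler}
For any Cayley configuration, we have
$$g_r(P)=(-1)^r\sum_{K\ {\rm independent}}(-1)^{|K|}.$$
\end{lemma}
\begin{proof}
Here $N=r+\ell-1$, and $Z$ is the hypersurface $\sum y_j\psi_j(t)=0$ in
$T=T'\times(\C^*)^\ell/\C^*$. Let $Y_K\subset T'$ be the set where the
$\psi_j$ with $j\in K$ vanish and the others do not. Rescale $y_j$ by
$\psi_j$ for $j\notin K$. The part of $Z$ above $Y_K$ becomes the product
of $Y_K$ and the fixed variety $\sum_{j\notin K}y_j=0$ in
$(\C^*)^\ell/\C^*$, whose class is
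$$q^{-1}\big((q-1)^{\ell-1}+(-1)^{\ell-|K|}(q-1)^{|K|}\big).$$
So (\ref{class}) gives
$$
[\CH]=(-1)^r\sum_K(1-q)^{|K|}[Y_K]=(-1)^r\sum_K(-q)^{|K|}[Z_K].
$$
For independent $K$, the coefficient of $q^{r-|K|}$ in $[Z_K]$ is the
permutation representation on the components of $Z_K$. It contains the
trivial representation once. Now apply Proposition \ref{count} in weight
$2r$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{cayley}.} Let $L$ be the vector space freely
spanned by symbols $[K]$, one for each basis $K$. Let $O\subset L$ be the
span of the elements
$$\sum_j\epsilon(J,j)\,[J\cup\{j\}],$$
where $J$ is independent with $r-1$ elements, and $j$ runs over the
indices which complete $J$ to a basis. Under $[K]\mapsto\phi_K$, these
become the Orlik-Solomon relations: they are obtained by dividing the
linear relation between the $\alpha_j$, $j\notin J$, by the product of
these $\alpha_j$. These relations generate all linear relations between
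the $\phi_K$ \cite[Section 4]{BV}. So $L/O\cong S_\Delta$, and this space
is non-zero.

The space $L/O$ is also the top reduced cohomology of the simplicial
complex of independent sets. This complex is shellable \cite{Bj}, so its
other reduced cohomology groups vanish. By Lemma \ref{euler}, we have
$\dim L/O=g_r(P)$. In particular $g_r(P)\neq0$, and Propositions
\ref{invariants} and \ref{count} give $s\geq r$. Every point of $C^0$ has
all $k_j\geq1$, so that $c\geq\ell$ and $s\leq r$. Thus $s=r$, and Theorem
\ref{main} yields
$$\dim S_A=\dim L/O.$$
It is now enough to show that the kernel of the map $[K]\mapsto R_K$ is
contained in $O$. Indeed, the equality of dimensions then forces this
kernel to be $O$, and the map to be surjective. We may assume that
$r\geq1$.

Let $\eta$ be a linear form on $L$ which vanishes on $O$, and fix a
generic $x$. Let $\Pi$ be the Minkowski sum of the convex hulls of the
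$A_j$, and let $X'$ be a smooth projective toric compactification of $T'$
whose fan refines the normal fan of $\Pi$. The closures $\overline Z_j$ of
the hypersurfaces $\psi_j=0$ are smooth, and they have normal crossings
with each other and with the boundary. Their $r$-fold intersections are
the finite sets $Z_K$; let $m_K$ be the number of points of $Z_K$. To
every point of $Z_K$, attach the number $\eta([K])/m_K$.

Let $J$ be independent with $r-1$ elements. The components of the curve
$\overline Z_J$ are permuted transitively by the monodromy, so they all
contain the same number of points of $Z_{J\cup\{j\}}$. Since $\eta$
vanishes on $O$, the sum of our numbers on each component, with the signs
$\epsilon(J,j)$, is zero. By the weight spectral sequence \cite[3.2]{D2},
the collections of numbers with this property form the space
$$\Gr^W_{2r}H^r\Big(X'\setminus\bigcup\overline Z_j\Big).$$
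This space has type $(r,r)$, so it is a quotient of
$F^r=H^0(X',K_{X'}+\sum\overline Z_j)$. Hence our numbers are the residues
of a form
$$
\sum_\gamma b_\gamma\,\frac{t^\gamma}{\psi_1\cdots\psi_\ell}\,\frac{dt}{t},
$$
where $\gamma$ runs over the interior lattice points of $\Pi$. The points
$\beta_\gamma=((1,\ldots,1),\gamma)$ lie in $C^0$, and we have
$$\sum_\gamma b_\gamma\,R_K(\beta_\gamma)(x)=\eta([K])$$
for every basis $K$.

Suppose that $\sum c_KR_K=0$ in $S_A$. By Theorem \ref{main}, the
functions $\sum c_KR_K(\beta_\gamma)$ all vanish, so
$\sum c_K\,\eta([K])=0$. As this holds for every $\eta$, the element
$\sum c_K[K]$ lies in $O$.
\hfill$\square$
\bigskip

\noindent
{\bf Example.} Suppose that every $A_j$ has dimension $r$, and that
$\ell>r$. Then $\Delta$ is a generic arrangement, and
$$\dim S_A=\binom{\ell-1}{r},$$
however large the $A_j$ may be. For $r=1$, the function $R_{\{j\}}$ is the
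sum of the residues at the roots of $\psi_j$, and the only relation is the
residue theorem $\sum_jR_{\{j\}}=0$. For $\ell=r+1$, the space $S_A$ is a
line.

If instead $A_j=\{0,w_j\}$ for all $j$, then $A$ is a Lawrence
configuration, and $\Delta$ is Gale dual to the $w_j$. In this case we
recover the count of \cite{CDS2}. Every arrangement defined over $\Q$
arises in this way, up to rescaling its vectors.
\bigskip

We end with a class of polytopes for which the Cayley structure is
automatic. Recall that $P$ is {\bf Gorenstein} if there is a point
$\beta_0\in M$ on which all primitive inner normals to the facets of $C$
take the value 1. Then $|\beta_0|=c$.

\begin{corollary}
If $P$ is Gorenstein and $S_A\neq0$, then $A$ is an essential Cayley
configuration with $\ell=c$ and $r=s$. In particular, $S_A$ is spanned by
the residues $R_K$.
\end{corollary}
\begin{proof}
The primitive normals are the vertices of a polytope $P^\vee$ which is
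combinatorially dual to $P$. By Theorem \ref{main}, we have
$g_s(P)\neq0$. The $g$-polynomials of dual polytopes have the same degree,
by a theorem of Kalai and Braden \cite[Theorem 4.5]{Br}. So
$\deg g_{P^\vee}\geq s$.

Choose a regular triangulation of $P^\vee$ without new vertices. Its
$h$-polynomial is coefficientwise at least $g_{P^\vee}$ \cite{St2}, and it
satisfies
$$
q^{N+1}h(q^{-1})=\sum_\tau q^{|\tau|}(1-q)^{N+1-|\tau|},
$$
where $\tau$ runs over the interior simplices and $|\tau|$ is the number
of vertices. So there is an interior simplex, with vertices
$\lambda_1,\ldots,\lambda_\ell$, such that $\ell\leq N+1-s=c$.

The form $\lambda=\sum\lambda_j$ is integral and lies in the interior of
the dual cone of $C$. Hence $\lambda(a_i)\geq1$ for all $i$. Write
$\beta_0=\sum u_ia_i$ with all $u_i>0$. Then
$$\ell=\lambda(\beta_0)\geq\sum u_i=c.$$
Therefore $\ell=c$, and $\lambda(a_i)=1$ for all $i$. The map
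$(\lambda_1,\ldots,\lambda_\ell)$ thus sends $A$ onto the standard basis of
$\Z^\ell$, so that $A$ is a Cayley configuration with $r=N+1-c=s$.

If some $v_j$ were not a linear combination of the others, the complex of
independent sets would be a cone. Lemma \ref{euler} would then give
$g_s(P)=0$. So $A$ is essential, and Theorem \ref{cayley} applies.
\end{proof}

\begin{thebibliography}{CDS2}

\bibitem[Ba]{Ba} V. Batyrev, Variations of the mixed Hodge structure of
affine hypersurfaces in algebraic tori, Duke Math. J. 69 (1993), 349--409.

\bibitem[BB]{BB} V. Batyrev and L. Borisov, Mirror duality and
string-theoretic Hodge numbers, Invent. Math. 126 (1996), 183--203.

\bibitem[BFP]{BFP} C. Berkesch, J. Forsg\aa rd and M. Passare,
Euler-Mellin integrals and $A$-hypergeometric functions, Michigan Math. J.
63 (2014), 101--123.

\bibitem[Be]{Be} F. Beukers, Algebraic $A$-hypergeometric functions,
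Invent. Math. 180 (2010), 589--610.

\bibitem[Bj]{Bj} A. Bj\"orner, The homology and shellability of matroids
and geometric lattices, in: Matroid applications, Cambridge University
Press, 1992, 226--283.

\bibitem[Br]{Br} T. Braden, Remarks on the combinatorial intersection
cohomology of fans, Pure Appl. Math. Q. 2 (2006), 1149--1186.

\bibitem[BV]{BV} M. Brion and M. Vergne, Arrangement of hyperplanes I:
Rational functions and Jeffrey-Kirwan residue, Ann. Sci. \'Ecole Norm.
Sup. 32 (1999), 715--741.

\bibitem[CDD]{CDD} E. Cattani, C. D'Andrea and A. Dickenstein, The
$A$-hypergeometric system associated with a monomial curve, Duke Math. J.
99 (1999), 179--207.

\bibitem[CD]{CD} E. Cattani and A. Dickenstein, Planar configurations of
lattice vectors and GKZ-rational toric fourfolds in ${\mathbb P}^6$, J.
Algebraic Combin. 19 (2004), 47--65.

\bibitem[CDR]{CDR} E. Cattani, A. Dickenstein and F. Rodriguez Villegas,
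The structure of bivariate rational hypergeometric functions, Int. Math.
Res. Not. (2011); arXiv:0907.0790.

\bibitem[CDS1]{CDS1} E. Cattani, A. Dickenstein and B. Sturmfels, Rational
hypergeometric functions, Compositio Math. 128 (2001), 217--240.

\bibitem[CDS2]{CDS2} E. Cattani, A. Dickenstein and B. Sturmfels, Binomial
residues, Ann. Inst. Fourier 52 (2002), 687--708.

\bibitem[CLS]{CLS} D. Cox, J. Little and H. Schenck, Toric varieties,
Amer. Math. Soc., 2011.

\bibitem[DK]{DK} V. Danilov and A. Khovanskii, Newton polyhedra and an
algorithm for computing Hodge-Deligne numbers, Math. USSR Izv. 29 (1987),
279--298.

\bibitem[D1]{D1} P. Deligne, \'Equations diff\'erentielles \`a points
singuliers r\'eguliers, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[D2]{D2} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40
(1971), 5--57.

\bibitem[DL]{DL} J. Denef and F. Loeser, Weights of exponential sums,
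intersection cohomology, and Newton polyhedra, Invent. Math. 106 (1991),
275--294.

\bibitem[GKZ]{GKZ} I. Gelfand, M. Kapranov and A. Zelevinsky,
Hypergeometric functions and toral manifolds, Funct. Anal. Appl. 23
(1989), 94--106.

\bibitem[MMW]{MMW} L. Matusevich, E. Miller and U. Walther, Homological
methods for hypergeometric families, J. Amer. Math. Soc. 18 (2005),
919--941.

\bibitem[RW]{RW} T. Reichelt and U. Walther, Weight filtrations on
GKZ-systems, Amer. J. Math. 144 (2022).

\bibitem[Sa]{Sa} Morihiko Saito, Mixed Hodge modules, Publ. Res. Inst.
Math. Sci. 26 (1990), 221--333.

\bibitem[SST]{SST} Mutsumi Saito, B. Sturmfels and N. Takayama, Gr\"obner
deformations of hypergeometric differential equations, Springer, 2000.

\bibitem[St1]{St1} R. Stanley, Generalized $h$-vectors, intersection
cohomology of toric varieties, and related results, Adv. Stud. Pure Math.
11 (1987), 187--213.

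\bibitem[St2]{St2} R. Stanley, Subdivisions and local $h$-vectors, J.
Amer. Math. Soc. 5 (1992), 805--851.

\bibitem[SZ]{SZ} J. Steenbrink and S. Zucker, Variation of mixed Hodge
structure I, Invent. Math. 80 (1985), 489--542.

\bibitem[Sti]{Sti} J. Stienstra, Resonant hypergeometric systems and
mirror symmetry, in: Integrable systems and algebraic geometry, World
Scientific, 1998, 412--452.

\end{thebibliography}

\end{document}
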